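# Agree Where to Meet: Near-Optimal Deterministic Oblivious Routing

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of fixing one path for every pair of vertices in an undirected graph, so as to minimize the worst congestion over a given set of traffic matrices. The usual relaxation, in which pairs may split their traffic, can be off by a factor of about $\sqrt n$. We give the first polylogarithmic approximation algorithms for this problem. For permutation traffic with arbitrary edge capacities, the ratio is $O(\log^2 n\log\log n)$. For unit capacities, we also approximate the best achievable competitive ratio within $O(\log^6 n(\log\log n)^2)$. The first result rests on a min–max theorem: the Borodin–Hopcroft lower bound becomes nearly tight on every graph once it is applied to contractions of the graph and combined with the cut bound.

The approach also handles virtual private networks with hard capacities. In the symmetric and asymmetric hose models with the no-bottleneck assumption, if some single-path routing respects the capacities, then we find one that exceeds them by a polylogarithmic factor. Finally, we determine for every graph how the optimal congestion of symmetric hose traffic falls when $k$ paths per pair are allowed.

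## 1 Introduction

An oblivious routing decides how to connect each pair of vertices before any traffic is seen. The subject is well understood when a pair may split its traffic over many paths. Every undirected graph then has an $O(\log n)$-competitive routing [Räc08], and the best routing for a given graph can be found by linear programming [ACF+03]. Much less is known about *deterministic* routings, which use one path per pair. The main general result is negative: in a graph of maximum degree $\Delta$, every such routing has congestion $\Omega(\sqrt n/\Delta)$ on some permutation [BH85, KKT91]. This bound is attained on the hypercube, but on other graphs it can be far from the truth. We show how to compute a nearly optimal deterministic routing for any given graph.

In the *single-path oblivious routing* problem, we are given a connected simple undirected graph $G=(V,E)$ with $n$ vertices, capacities $u_e>0$, and a set $\mathcal D$ of nonnegative demand matrices. A routing $P$ specifies a simple path $P_{st}$ for each ordered pair $(s,t)$, where $P_{ss}$ has no edges. We wish to minimize

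$$\operatorname{cong}(P,\mathcal D)=\max_{D\in\mathcal D}\ \max_{e\in E}\ \frac1{u_e}\sum_{(s,t):\,e\in P_{st}}D_{st}.$$

The minimum is denoted $\mathsf{Opt}$. We consider three standard demand sets.

- **Symmetric hose.** Each vertex has a bound $b_s\ge0$, and $\sum_t(D_{st}+D_{ts})\le b_s$.
- **Asymmetric hose.** Each vertex has two bounds, with $\sum_tD_{st}\le a_s$ and $\sum_sD_{st}\le b_t$. Setting both bounds to one on a terminal set $K$, and to zero elsewhere, gives *permutation traffic* on $K$.
- **All routable demands.** The set $\mathcal D$ consists of all demands on a terminal set $K$ that can be routed fractionally within the capacities. Here $\operatorname{cong}(P,\mathcal D)$ is the *competitive ratio* of $P$.

The hose models [FST97, DGG+99] describe a virtual private network (VPN), whose customer declares only the total traffic at each site. In a network with hard capacities, the VPN can be provisioned exactly when $\mathsf{Opt}\le1$. Gupta et al. [GKK+01] showed that capacitated feasibility is NP-hard, and gave a bicriteria algorithm whose guarantee is relative to the best *tree* routing.

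Neither tree routings nor split routings are good proxies for $\mathsf{Opt}$. For permutations on the hypercube, a split routing achieves polylogarithmic congestion [VB81], the best single-path routing has congestion $\tilde\Theta(\sqrt n)$ [KKT91], and every tree routing has congestion $\tilde\Omega(n)$. To our knowledge, no subpolynomial approximation ratio was known for any of the three demand sets.

*Preliminaries.* We write $\delta(S)$ for the set of edges with exactly one end in $S$, and $\partial(S)$ for their total capacity. For vertex weights, $b(S)=\sum_{v\in S}b_v$. A set *separates* two vertices if it contains exactly one of them, and it *splits* $Q$ if it separates two vertices of $Q$. In the hose models, $\eta$ is the largest bound divided by the smallest capacity $u_{\min}$. The *no-bottleneck assumption*, which is customary in unsplittable routing, says that $\eta\le1$.

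For each demand set, the congestion of a given routing can be computed with one linear program per edge. Our algorithms may therefore try several values of a parameter and keep the best routing.

### 1.1 Our Results and Techniques

Consider the symmetric hose model, and let $B=b(V)$. Call $S$ *light* if $b(S)\le B/2$. A *light partition* is a partition of $V$ into light sets. Define

$$\Lambda_{\rm cut}=\max_{\emptyset\ne S\text{ light}}\frac{b(S)}{\partial(S)},\qquad \Lambda_{\rm part}=\max_{\Pi\text{ light partition}}\frac{B}{\sqrt{\sum_{S\in\Pi}\partial(S)^2}},\qquad \Lambda=\max\{\Lambda_{\rm cut},\Lambda_{\rm part}\}.$$

If there is no light partition, then $\Lambda_{\rm part}=0$.

**Theorem 1.** *In the symmetric hose model,*
$$\Lambda/4\ \le\ \mathsf{Opt}\ \le\ O(\log^2n)\cdot(\Lambda+\eta).$$
*A deterministic polynomial-time algorithm finds a routing of congestion $O(\log^2n\log\log n)\cdot(\Lambda+\eta)$.*

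With unit bounds and capacities, the partition into singletons recovers the bound $\Omega(\sqrt n/\Delta)$. In this case $\eta=1\le\mathsf{Opt}$, so the theorem determines $\mathsf{Opt}$ within $O(\log^2 n)$.

Two extreme graphs explain the formula. In a star, all pairs can meet at the center, and only cuts matter. In a bounded-degree expander, the cut bound is constant, but at congestion $\lambda$ a vertex can be the meeting point of only $O(\lambda^2)$ pairs. The meeting points must then be spread over the whole graph. A general graph mixes these behaviors at many scales.

We give each terminal a set of *hubs*, so that any two terminals share a hub, and we connect each terminal to its hubs by one connected subgraph. A terminal pays for an edge only once, however many of its paths use it. To choose the hubs, we use a tree that approximates all cuts of $G$. The partition bound lets us distribute the pairs among the leaves so that each subtree receives a number of pairs at most quadratic in its boundary. A space-filling curve ensures that these pairs involve only linearly many terminals. See §2.

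Our second result allows sources and sinks to have different bounds.

**Theorem 2.** *In the asymmetric hose model, a randomized polynomial-time algorithm finds, with high probability, a routing of congestion $O(\log^4n\log\log n)\cdot(\mathsf{Opt}+\eta)$.*

The new difficulty is that the sinks may be too heavy to move to a common place, so their locations matter. We let each source sample hubs at random, at the highest rate that the cuts allow. Each sink then selects a set of hubs that a random source is likely to hit. The main step, in §3, extracts such sets of low total load from an optimal routing.

**Corollary 3.** *For arbitrary capacities, permutation traffic on any terminal set admits an $O(\log^2n\log\log n)$-approximation, and the asymmetric hose model with bounds in $\{0,1\}$ admits an $O(\log^4n\log\log n)$-approximation. For arbitrary bounds with $\eta\le1$ and $\mathsf{Opt}\le1$, Theorems 1 and 2 give routings that exceed the capacities by at most these respective factors.*

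The short proof is in Appendix A. Our third result is a single-path counterpart of [ACF+03].

**Theorem 4.** *Given a unit-capacity graph and a terminal set, a polynomial-time algorithm finds a single-path routing whose competitive ratio is within $O(\log^6n(\log\log n)^2)$ of the best possible.*

Here whole clusters of vertices play the role of terminals. We extract a nested family of symmetric hose instances and show that each can be solved with hubs inside its own cluster (§4).

Finally, suppose that each pair may split its traffic in fixed proportions over at most $k$ paths. Let $\mathsf{Opt}_k$ be the resulting optimum, and let $\psi(x)=\min\{x,kx^2\}$. Define $\Lambda_k$ as the least $\lambda\ge\Lambda_{\rm cut}$ such that $\sum_{S\in\Pi}\psi(\lambda\partial(S)/B)\ge1$ for every light partition $\Pi$.

**Theorem 5.** *In the symmetric hose model, $\Lambda_k/16\le\mathsf{Opt}_k\le O(\log^2n)\cdot(\Lambda_k+\eta/k)$. The upper bound can be achieved in time polynomial in $k$ and the input size, at the cost of a further $O(\log\log n)$ factor.*

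For permutations on the hypercube, this gives $\mathsf{Opt}_k=\tilde\Theta(1+\sqrt{n/k})$. The lower bound that follows directly from [KKT91] is $\tilde\Omega(\sqrt n/k)$; see [ZHR23].

### 1.2 Related Work

Räcke [Räc02] introduced hierarchical decompositions to obtain split oblivious routings for general graphs. We use later versions of this tool [HHR03, Räc08, Haj26] as black boxes. Routing multicast traffic through such decompositions goes back to Maggs et al. [MMVW97]. Semi-oblivious routing [ZHR23] avoids the Borodin–Hopcroft bound with few paths per pair, but it chooses among them after seeing the demand.

Most work on the hose model minimizes a linear reservation cost without capacities; see the survey [Che07]. For that objective, a tree is optimal in the symmetric case [GOS13], and constant factors are known in the asymmetric case [EGOS07]. With capacities, the split version is solvable in polynomial time [ER04]. Congestion minimization with demand-dependent routing is studied in [ABL21]. Describing the worst load on an edge by a vertex cover, as we do, is standard in this literature. Our lower bounds extend the counting argument of [BH85, KKT91].

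Pairwise intersecting hub sets form a quorum system, and square-root constructions of these are classical [Mae85]. Golovin et al. [GGM+06] place a given quorum system in a network to minimize congestion, whereas we must also design the system. The closest precursor of our hub assignment is due to Hu, Koutris and Blanas [HKB21]. They compute Cartesian products on tree networks by packing squares, using the same sum-of-squares condition that appears in Lemma 12.

## 2 The Symmetric Hose Model

Suppose that each vertex $s$ with $b_s>0$ has a connected subgraph $F_s$ containing $s$, and that any two of these subgraphs share a vertex. Route $(s,t)$ inside $F_s\cup F_t$. All traffic on an edge $e$ then has an endpoint $s$ with $e\in F_s$. So the load on $e$ is at most

$$\sum_{s:\,e\in F_s}b_s.\tag{1}$$

We first describe the tools used to build such subgraphs. We then prove the lower bound (§2.1) and choose the hubs (§2.2).

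**Hierarchies.** A *hierarchy* $\mathcal T$ is a laminar family of nonempty subsets of $V$ that contains $V$ and all singletons. Its members are *clusters*, and those other than $V$ are *proper*. We view $\mathcal T$ as a rooted tree in which the edge above $C$ has capacity $\partial(C)$. It has *quality* $\alpha$ if, for every $S\subseteq V$, some family of proper clusters of total capacity at most $\alpha\,\partial(S)$ separates all pairs that $S$ separates.

**Theorem 6 ([Haj26, Theorem 1]).** *Every capacitated graph has a hierarchy of quality $O(\log n)$. One of quality $O(\log n\log\log n)$ can be found in deterministic polynomial time.*

The earlier construction of Räcke and Shah [RS14] would also suffice, at the cost of a factor $\sqrt{\log n}$ in our algorithms.

**Light sides.** Let $X$ be a cluster carrying vertex weights of total $W$, with no vertex heavier than $W/2$. The *light side* of a cluster $C\subsetneq X$ is $C$ if its weight is at most $W/2$, and $X\setminus C$ otherwise. The clusters heavier than $W/2$ form a chain. Hence the light sides form a laminar family on $X$ that contains all singletons. When $X=V$, adding $V$ to this family gives a hierarchy with the same cuts as $\mathcal T$, and so with the same quality.

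**Decomposition trees.** A *decomposition tree* has leaf set $V$. Each of its nodes is mapped to a vertex of $G$, with leaves mapped to themselves. Each tree edge $f$ is mapped to a path $\pi(f)$ between the images of its ends. Let $S_f$ be the set of leaves on one side of $f$.

**Theorem 7 ([Räc08]).** *One can compute in polynomial time a distribution on polynomially many decomposition trees such that, for every $e\in E$,*
$$\mathbb E\sum_{f:\,e\in\pi(f)}\partial(S_f)=O(\log n)\,u_e.$$

**Lemma 8.** *Let $\mathcal T$ have quality $\alpha$. Let $Q_1,\dots,Q_N\subseteq V$ have weights $w_i\le\lambda u_{\min}$. Suppose that each proper cluster $C$ splits sets of total weight at most $\lambda\partial(C)$. Then we can find connected subgraphs $F_i\supseteq Q_i$ in deterministic polynomial time such that, for every edge $e$,*
$$\sum_{i:\,e\in F_i}w_i=O(\alpha\lambda\log n)\,u_e.$$

*Proof.* If $S$ splits $Q_i$, then so does some cluster in the family associated with $S$. Thus every $S\subseteq V$ splits sets of total weight at most $\alpha\lambda\partial(S)$.

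For each $i$ independently, sample a tree from Theorem 7. Let $F_i$ consist of $Q_i$ and the paths $\pi(f)$ for which $S_f$ splits $Q_i$. These edges $f$ form the smallest subtree containing $Q_i$, so $F_i$ is connected. The expected weight on $e$ is at most
$$\mathbb E\sum_{f:\,e\in\pi(f)}\alpha\lambda\partial(S_f)=O(\alpha\lambda\log n)\,u_e.$$
Each $i$ contributes at most $\lambda u_e$, so a Chernoff bound gives the claim for all edges with high probability. Each $F_i$ has polynomially many possible values, so the choice can be derandomized with pessimistic estimators [Rag88]. ∎

### 2.1 The Lower Bound

**Definition 9.** *An $L$-cover of a routing $P$ assigns to each edge $e$ a set $O_e\subseteq V$ with $b(O_e)\le Lu_e$, such that $O_e$ contains $s$ or $t$ whenever $e\in P_{st}$.*

A routing of congestion $\lambda$ has a $2\lambda$-cover. Indeed, the maximum load on $e$ is the value of a linear program. Its dual gives $y\ge0$ with $\sum_vb_vy_v\le\lambda u_e$ and $y_s+y_t\ge1$ whenever $e\in P_{st}$. Take $O_e=\{v:y_v\ge1/2\}$.

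The next lemma therefore implies $\mathsf{Opt}\ge\Lambda/4$.

**Lemma 10.** *If some routing has an $L$-cover, then:*

1. *$b(S)\le L\partial(S)$ for every light set $S$;*
2. *$B^2\le4L^2\sum_{S\in\Pi}\partial(S)^2$ for every light partition $\Pi$.*

*Proof.* Let $O(S)=\bigcup_{e\in\delta(S)}O_e$, so that $b(O(S))\le L\partial(S)$. Every pair separated by $S$ has an endpoint in $O(S)$. Hence $O(S)$ contains all of $S$ or all of $V\setminus S$. This proves part 1.

Let $Z(S)=S\cup O(S)$. By part 1, $b(Z(S))\le2L\partial(S)$ for $S\in\Pi$. We claim that every pair $(s,t)$ lies in $Z(S)\times Z(S)$ for some $S\in\Pi$.

Follow $P_{st}$ until it is first in a part $S$ with $t\in Z(S)$. This happens at the latest in the part containing $t$. If it happens at the start, then $s\in S$. Otherwise, the path has just entered $S$ along an edge $e$ from a part $S'$ with $t\notin Z(S')$. Then $t\notin O_e$, so $s\in O_e\subseteq Z(S)$. This proves the claim.

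Summing $b_sb_t$ over all ordered pairs gives $B^2\le\sum_{S\in\Pi}b(Z(S))^2$, which proves part 2. ∎

### 2.2 Finding Good Hubs

We first arrange all pairs on a line so that each interval involves few terminals. The arrangement is the Z-order curve [Mor66].

**Lemma 11.** *Consider $N$ items with positive weights, each at most $w$, and of total $W$. We can compute a point $z(i,j)\in[0,1)$ for each ordered pair of items with the following property. For any half-open interval $I$ of length $\ell$, the items that occur in pairs with $z(i,j)\in I$ have total weight at most $8W\sqrt\ell+12w$.*

*Proof.* Let $q$ be the least power of two with $q\ge N$, so that $W/q\le w$. Give item $i$ the index
$$x_i=\lfloor q(w_1+\dots+w_{i-1})/W\rfloor.$$
Any $\sigma$ consecutive indices hold items of total weight at most $\sigma W/q+w$.

Number the cells of a $q\times q$ table from $0$ to $q^2-1$, by numbering its four quadrants one after another, recursively. For each power of two $\sigma\le q$, the numbering breaks into runs of $\sigma^2$ cells, each forming a $\sigma\times\sigma$ square. Let $z(i,j)$ be the number of cell $(x_i,x_j)$, divided by $q^2$.

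The interval $I$ corresponds to $M\le\ell q^2+1$ consecutive cells, and we may assume $M\ge1$. Let $\sigma$ be the least power of two with $\sigma^2\ge M$. Then $\sigma\le2q\sqrt\ell+2$, and the $M$ cells lie in at most two $\sigma\times\sigma$ squares. Their rows and columns form at most four runs of $\sigma$ indices. The weight involved is thus at most $4(\sigma W/q+w)\le8W\sqrt\ell+12w$. ∎

**Lemma 12.** *Consider items as in Lemma 11. Let $\mathcal L$ be a laminar family on a set $X$ that contains all singletons and has capacities $c(R)>0$. Suppose that every partition $\Pi\subseteq\mathcal L$ of $X$ satisfies $\sum_{R\in\Pi}c(R)^2\ge(W/\lambda)^2$.*

*Then we can compute, without knowing $\lambda$, pairwise intersecting nonempty sets $H_i\subseteq X$, one per item. For each $R\in\mathcal L$, the items with $H_i\cap R\ne\emptyset$ have total weight at most $8\lambda c(R)+12w$.*

*Proof.* View $\mathcal L$ as a tree hanging from a root, and give the edge above $R$ capacity $c(R)^2$. The minimal cuts between the root and the leaves are the partitions of $X$ into members of $\mathcal L$. So a maximum flow to the leaves has value at least $(W/\lambda)^2$. Scaling it to value one gives a distribution $\mu$ on $X$ with
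$$\mu(R)\le(\lambda c(R)/W)^2\qquad\text{for all }R\in\mathcal L.$$

Order $X$ so that each member of $\mathcal L$ is consecutive. In this order, divide $[0,1)$ into half-open intervals of lengths $\mu(v)$. The hub of the pair $(i,j)$ is the vertex whose interval contains $z(i,j)$. Let $H_i$ be the set of hubs of all pairs that involve $i$. Each $R$ corresponds to an interval of length $\mu(R)$, so Lemma 11 gives the bound. ∎

### 2.3 Completing the Proof of Theorem 1

Fix a hierarchy of quality $\alpha$. The items are the vertices $s$ with $b_s>0$.

If some vertex $z$ has $b_z>B/2$, set $Q_s=\{s,z\}$. A cluster $C$ splits $Q_s$ only if $s$ lies on the side of $C$ that avoids $z$. This side is light, so its weight is at most $\Lambda\partial(C)$.

Otherwise, apply Lemma 12 to the light sides of the proper clusters, with $c=\partial$. Its hypothesis holds for $\lambda=\Lambda$, by the definition of $\Lambda_{\rm part}$. Set $Q_s=\{s\}\cup H_s$. If $C$ splits $Q_s$, then $Q_s$ meets the light side $R$ of $C$. The total weight of such sets is at most
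$$b(R)+8\Lambda\partial(C)+12\max_sb_s\ \le\ (9\Lambda+12\eta)\,\partial(C).$$

In both cases the sets $Q_s$ intersect pairwise. Lemma 8 and (1) give a routing of congestion $O(\alpha\log n)(\Lambda+\eta)$. The two bounds on $\alpha$ in Theorem 6 complete the proof. ∎

## 3 The Asymmetric Hose Model

Let $A=a(V)$ and $B=b(V)$. Reversing all paths if necessary, assume $A\le B$. Every routing has congestion at most $A/u_{\min}\le n\eta$. We may therefore assume $A>2\eta u_{\min}$, so that no vertex has $a_v>A/2$. By trying $O(\log n)$ values, we may also fix $L$ with
$$2(\mathsf{Opt}+\eta)\le L\le4(\mathsf{Opt}+\eta).$$
Every vertex is treated as both a source and a sink, possibly of weight zero.

Take a hierarchy of quality $\alpha$ and replace each proper cluster by its light side with respect to $a$. Now $a(R)\le A/2$ for every proper cluster $R$. Set $p(V)=1$. For a proper cluster $R$, let $p(R)$ be
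$$\min\Big\{1,\ \min_{R\subseteq R'\ne V}\frac{2L\partial(R')}{A}\Big\},$$
rounded up to a multiple of $1/n$. The values $p$ do not increase going down the tree. Since $A/n\le\eta u_{\min}$, we also have

$$A\,p(R)\le3L\partial(R).\tag{2}$$

Call $H\subseteq V$ *rich* if it supports a probability distribution $y$ with $y(R)\le p(R)$ for every cluster $R$. Equivalently, the root can send one unit of flow to $H$ under the capacities $p$.

**Sampling a subtree.** Keep the root. Then keep each child $R$ of a kept cluster $R'$ independently with probability $p(R)/p(R')$. Overall, $R$ is kept with probability $p(R)$. The *sample* is the set of kept leaves. We use the rounding theorem for group Steiner trees.

**Theorem 13 ([GKR00]).** *If a set $H$ of leaves can receive a unit flow from the root under the capacities $p$, then the sample meets $H$ with probability $\Omega(1/\log n)$.*

**Algorithm overview.** Each source takes $O(\log^2n)$ samples as its hubs. Each sink takes a rich set as its hubs, and so meets every source with high probability. We show in §3.1 that the sinks can do this with low load, and in §3.2 how to find their sets.

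### 3.1 Existence of Good Sets for the Sinks

Let $P^*$ be an optimal routing. Duality, as in §2.1, gives sets $O_e$ and $O'_e$ with $a(O_e)\le Lu_e$ and $b(O'_e)\le Lu_e$, such that $e\in P^*_{st}$ implies $s\in O_e$ or $t\in O'_e$. Let $O(R)$ and $O'(R)$ be the unions of these sets over $e\in\delta(R)$. Each union has weight at most $L\partial(R)$.

Call a cluster $R$ a *core* cluster if $b(R)\ge A/2$. Every cluster containing a core cluster is also core.

**Lemma 14.** *Every proper cluster $R$ satisfies $a(R)\le L\partial(R)$. If $R$ is core, then $A\le2L\partial(R)$. Otherwise, $b(R)\le L\partial(R)$.*

*Proof.* The paths entering $R$ show that $V\setminus R\subseteq O(R)$ or $R\subseteq O'(R)$. Hence $L\partial(R)\ge\min\{A/2,b(R)\}$. This proves the last two claims, and the first claim when $R$ is core.

Similarly, the paths leaving $R$ show that $L\partial(R)\ge\min\{a(R),B-b(R)\}$. If $R$ is not core, then $B-b(R)\ge A/2\ge a(R)$. ∎

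An optimal path may alternate many times between edges charged to its source and edges charged to its sink. The next lemma shows that one change is enough.

**Lemma 15.** *There are rich sets $H_t^*$, one per sink, such that for every proper cluster $R$, the sinks $t$ for which $R$ splits $\{t\}\cup H^*_t$ have total weight at most $2L\partial(R)$.*

*Proof.* Say that a proper cluster $R$ *admits* a source $s$ if $s\in R$, or $s\in O(R)$, or $R$ is core. By Lemma 14, the sources admitted by $R$ have weight at most $2L\partial(R)$.

Say that $s$ *reaches* $v$ if every proper cluster containing $v$ admits $s$. In particular, $s$ reaches itself. A source that reaches a vertex of $R$ is admitted by every proper cluster containing $R$. These sources therefore have total weight at most $A\,p(R)$.

Walk along $P^*_{st}$ backwards from $t$, and let $v(s,t)$ be the first vertex that $s$ reaches. Set $H^*_t=\{v(s,t):s\in V\}$. If $s$ is drawn with probability $a_s/A$, then $v(s,t)$ lies in $R$ with probability at most $p(R)$. Thus $H_t^*$ is rich.

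Suppose that $R$ separates $t$ from $v=v(s,t)$, and that $t\notin O'(R)$. We claim that $t\in R$ and that $R$ is not core.

The walk from $t$ to $v$ uses an edge $e=xy$ of $\delta(R)$, in the direction from $x$ to $y$. The vertex $x$ comes strictly before $v$, so $s$ does not reach $x$. Let $R'$ be a proper cluster that contains $x$ and does not admit $s$.

Since $t\notin O'_e$, we have $s\in O_e$. Every cluster separating $x$ from $y$ therefore admits $s$, and so $R'$ contains both $x$ and $y$. By laminarity, $R'\supseteq R$. If $v\in R$, then $R'$ admits $s$ because $s$ reaches $v$. If $R$ is core, then so is $R'$, and again it admits $s$. Both cases are impossible, which proves the claim.

Hence every sink whose set is split by $R$ lies in $O'(R)$, or lies in $R$ with $R$ not core. By Lemma 14, these sinks have weight at most $2L\partial(R)$. ∎

### 3.2 Finding Good Sets for the Sinks

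**Lemma 16.** *We can find rich sets $H'_t$ in polynomial time such that, for every proper cluster $R$, the sinks $t$ for which $R$ splits $\{t\}\cup H'_t$ have total weight $O(L\log n)\,\partial(R)$.*

*Proof.* Fix a sink $t$ and nonnegative costs on the clusters. We first show how to find a rich set $H$ that minimizes the total cost of the clusters splitting $\{t\}\cup H$.

By integrality of flows, we may take $H$ to be the support of a feasible distribution $y$ whose values are multiples of $1/n$. A cluster $R$ then splits $\{t\}\cup H$ exactly when $t\notin R$ and $y(R)>0$, or $t\in R$ and $y(R)<1$. Both the cost and the constraint at $R$ depend only on $y(R)$, which has $n+1$ possible values. A bottom-up dynamic program, merging children one at a time, finds the minimum.

We now use the potential method of [AAF+97]. Let $\varepsilon_{tR}=b_t/(2L\partial(R))\le1$, and start with $\varphi_R=1$ for every proper cluster. Process the sinks in any order. For sink $t$, choose $H'_t$ of minimum cost under the costs $\varphi_R\varepsilon_{tR}$. Then multiply $\varphi_R$ by $1+\varepsilon_{tR}/2$ for each $R$ that splits $\{t\}\cup H'_t$.

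Let $\varphi^{\rm end}_R$ be the final values and $\Phi$ their sum. Each step raises $\sum_R\varphi_R$ by half the cost of $H'_t$. This is at most half the cost of $H_t^*$ under the final values. There are at most $2n$ clusters, so Lemma 15 gives
$$\Phi-2n\ \le\ \frac12\sum_R\varphi^{\rm end}_R\sum_{t:\,R\text{ splits }\{t\}\cup H^*_t}\varepsilon_{tR}\ \le\ \frac\Phi2 .$$
Thus $\Phi\le4n$. Since $1+\varepsilon/2\ge(3/2)^\varepsilon$ on $[0,1]$, the values $\varepsilon_{tR}$ charged to any one cluster sum to $O(\log n)$. ∎

### 3.3 Completing the Proof of Theorem 2

For each source $s$, let $H_s$ be the union of $r=\Theta(\log^2n)$ independent samples. By Theorem 13 and a union bound, with high probability every $H_s$ meets every $H'_t$.

A cluster $R$ splits $\{s\}\cup H_s$ only if $s\in R$ or $H_s$ meets $R$. Sources of the first kind have weight at most $L\partial(R)$, by Lemma 14. Those of the second kind have expected weight at most $rA\,p(R)\le3rL\partial(R)$, by (2). The sources act independently and each has weight at most $L\partial(R)$. So, with high probability, the total is $O(rL)\,\partial(R)$ for every $R$.

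Apply Lemma 8, with $\lambda=O(L\log^2n)$, to the sets $\{s\}\cup H_s$ with weights $a_s$ and the sets $\{t\}\cup H'_t$ with weights $b_t$. Call the resulting subgraphs $F_s$ and $F'_t$, and route $(s,t)$ inside $F_s\cup F'_t$. The load on $e$ is at most
$$\sum_{s:\,e\in F_s}a_s+\sum_{t:\,e\in F'_t}b_t=O(\alpha L\log^3n)\,u_e.$$
Theorem 6 gives the stated bound. ∎

## 4 The Optimal Competitive Ratio

In this section all capacities are one, and $\mathcal D$ is the set of routable demands on a terminal set $K$ with $|K|\ge2$. A cluster $C$ exchanges at most $\partial(C)$ units with the rest of the graph. Its terminals can therefore share one subgraph at a *price* of $\partial(C)$. We first identify the clusters for which this is worthwhile, and then arrange for them to meet.

We need two known results. Let $\mathcal D_{\mathcal T}$ be the set of demands on $K$ in which the pairs separated by each proper cluster $C$ have total demand at most $\partial(C)$.

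**Theorem 17 ([HHR03]).** *One can compute in polynomial time a hierarchy of depth $h=O(\log n)$ such that any demand that fits in the tree can be routed fractionally in $G$ with congestion $\beta=O(\log^2n\log\log n)$.*

Thus $\mathcal D_{\mathcal T}\subseteq\beta\mathcal D$. The hierarchy also has quality at most $\beta$. To see this, apply the theorem to a maximum tree flow from $S$ to $V\setminus S$, all of which must cross $\delta(S)$.

**Theorem 18 ([GVY97]).** *For any set of pairs in a capacitated tree, the minimum multicut is at most twice the maximum total multicommodity flow.*

### 4.1 Extracting Hose Instances

We have $1\le\mathsf{Opt}\le|E|$. By trying powers of two, fix $L$ with $2\beta\,\mathsf{Opt}\le L\le4\beta\,\mathsf{Opt}$. Values of $L$ for which the construction below fails are discarded.

An optimal routing $P^*$ has congestion at most $L/2$ on $\mathcal D_{\mathcal T}$. Apply Theorem 18 to the terminal pairs whose paths use an edge $e$. This gives a family $\mathcal O_e$ of proper clusters, of total price at most $L$, that separates all those pairs.

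Call a proper cluster *cheap* if its price is at most $L$. Every member of $\mathcal O_e$ is cheap. Call a cheap cluster $C$ *tight* if its terminals cannot be covered at total price less than $\partial(C)$ by cheap clusters inside $C$. Tight clusters can be identified bottom-up.

Let $\mathcal X$ consist of $V$ and the tight clusters with at least two vertices. The *blocks* of $X\in\mathcal X$ are the maximal tight clusters strictly inside $X$. A terminal of $X$ that lies in no block is *exposed*. Note that any cluster separating two vertices of $X$ is strictly inside $X$.

**Lemma 19.** *For every $X\in\mathcal X$:*

1. *No cheap cluster $C'\subsetneq X$ contains an exposed terminal.*
2. *At most one terminal is exposed.*
3. *We can compute weights $b$, supported on the terminals in the blocks, such that $b(C)=\partial(C)$ for each block $C$, and $b(C')\le\partial(C')$ for each cheap cluster $C'\subsetneq X$.*

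*Proof.* Let $C'\subsetneq X$ be cheap. Take a cheapest cover of its terminals by cheap clusters inside $C'$. Its price is at most $\partial(C')$. Its members are tight, since otherwise the cover could be improved, and so each lies in a block. This proves part 1.

If two terminals were exposed, no cheap cluster would separate them. But $\mathcal O_e$ separates them for any edge $e$ on their path in $P^*$. This proves part 2.

For part 3, fix a block $C$. Send a maximum flow from the tree edge above $C$ to the terminals of $C$, treating clusters that are not cheap as having infinite capacity. Since $C$ is tight, the flow has value $\partial(C)$. Let $b_v$ be the flow received by $v$. This gives the required inequality for cheap clusters inside blocks. For any other cheap $C'\subsetneq X$, add these inequalities over the cover above. ∎

Fix $X$ and these weights, and let $W=b(V)$. For each edge $e$, let $O_e$ consist of the vertices of weight zero and the vertices in members of $\mathcal O_e$ that are strictly inside $X$. By part 3, $b(O_e)\le L$. These sets form an $L$-cover of $P^*$, so Lemma 10 applies to $b$.

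### 4.2 Meeting Inside a Cluster

**Lemma 20.** *For each $X\in\mathcal X$, we can compute sets $H_C\subseteq X$, one per block $C$, with the following properties.*

1. *The sets intersect pairwise, and each contains the exposed terminal if there is one.*
2. *For every cluster $C'\subsetneq X$, the blocks $C$ for which $C'$ splits $Q_C=(K\cap C)\cup H_C$ have total price $O(L)\,\partial(C')$.*

*Proof.* Fix $C'$, and let $R$ be either $C'$ or $X\setminus C'$. If $C'$ splits $Q_C$, then $Q_C$ meets $R$. At most one block strictly contains $C'$, and every other block is contained in $R$ or disjoint from it. The price in property 2 is therefore at most

$$L+b(R)+\sum_{C:\,H_C\cap R\ne\emptyset}\partial(C).\tag{3}$$

We distinguish three cases.

*Case 1: a terminal $z$ is exposed.* Set $H_C=\{z\}$, and choose $R$ to avoid $z$. For each terminal $s\in R$, the path $P^*_{sz}$ uses an edge $e\in\delta(C')$. Some member of $\mathcal O_e$ separates $s$ from $z$. By Lemma 19(1), that member contains $s$. The terminals of $R$ are thus covered by cheap clusters strictly inside $X$, of total price at most $L\partial(C')$. Hence $b(R)\le L\partial(C')$, and the sum in (3) is empty.

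*Case 2: no terminal is exposed and $W\le2L$.* Let all the sets $H_C$ consist of the same vertex of $X$. The total price of all blocks is $W\le2L$.

*Case 3: no terminal is exposed and $W>2L$.* Every vertex has weight at most $L<W/2$, so light sides within $X$ are defined. Take $R$ to be the light side of $C'$. Lemma 10(1), applied to $C'$ or to $V\setminus C'$, gives $b(R)\le L\partial(C')$.

Give each light side the price of its cluster as its capacity. If two clusters have the same light side, use the smaller price. We apply Lemma 12 with the blocks as items, their prices as weights, and $\lambda=4L$. The sum in (3) is then at most $32L\partial(C')+12L$, as required.

It remains to check the hypothesis of Lemma 12. Suppose that the light sides of $C_1,\dots,C_j$ partition $X$. We must show that
$$\Sigma:=\sum_i\partial(C_i)^2\ \ge\ \frac{W^2}{16L^2}.$$

At most one of these light sides is a complement $X\setminus C_i$, since such complements are nested and nonempty. If there is one, replace it by $V\setminus C_i$. This gives a light partition of $V$, and Lemma 10(2) yields $\Sigma\ge W^2/(4L^2)$. The same bound holds if $X=V$.

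Otherwise, the clusters $C_i$ partition $X$, and $\partial(X)\le L$. Adding the part $V\setminus X$ and applying Lemma 10(2) gives $\Sigma\ge W^2/(4L^2)-L^2$. This is enough when $W\ge4L^2$.

Suppose finally that $W<4L^2$. The target $W^2/(16L^2)$ is then smaller than both $L^2$ and $W$. If some $C_i$ is not cheap, then $\Sigma>L^2$. If all are cheap, then unit capacities and Lemma 19(3) give
$$\Sigma\ge\sum_i\partial(C_i)\ge\sum_ib(C_i)=W.\qquad∎$$

### 4.3 Completing the Proof of Theorem 4

Each tight cluster $C$ is a block of exactly one $X\in\mathcal X$, and so receives one set $Q_C\subseteq X$. A cluster $C'$ can split this set only if $C'\subsetneq X$. For fixed $C'$, there are at most $h$ such sets $X$.

Apply Lemma 8 to all the sets $Q_C$, with weights $\partial(C)\le L$ and $\lambda=O(hL)$. We obtain connected subgraphs $F_C$ such that
$$\sum_{C:\,e\in F_C}\partial(C)=O(\beta hL\log n)\qquad\text{for every }e\in E.$$

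For distinct terminals $s$ and $t$, let $X$ be the smallest member of $\mathcal X$ that contains both. If they lie in blocks of $X$, these blocks $C$ and $C'$ are different, and we route the pair inside $F_C\cup F_{C'}$. Otherwise, one terminal is exposed and the other lies in a block $C$, and we route inside $F_C$.

Every edge on the path belongs to $F_C$ for some cluster $C$ that separates $s$ from $t$. In a routable demand, the pairs separated by $C$ carry at most $\partial(C)$ units. The competitive ratio is therefore
$$O(\beta hL\log n)=O(\beta^2h\log n)\cdot\mathsf{Opt}=O(\log^6n(\log\log n)^2)\cdot\mathsf{Opt}.\qquad∎$$

## 5 Routing on Several Paths

We prove Theorem 5 by adapting the two halves of §2.

**Lower bound.** Consider a $k$-path routing of congestion $\lambda$. Let $f_e(s,t)$ be the fraction of the $(s,t)$ traffic that uses $e$. Duality gives $y_e\ge0$ with
$$\sum_vb_vy_e(v)\le\lambda u_e,\qquad y_e(s)+y_e(t)\ge f_e(s,t).$$
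For any cut $\delta(S)$, the quantity $\sum_{e\in\delta(S)}y_e(v)$ is at least $1/2$ for all $v$ on one of the two sides. Hence $\Lambda_{\rm cut}\le2\lambda$.

Fix a light partition. For each part $S$, define
$$Z_S(v)=\mathbf 1[v\in S]+2\sum_{e\in\delta(S)}y_e(v),\qquad x_S=\frac{4\lambda\partial(S)}B.$$
If $v$ is drawn with probability $b_v/B$, then $\mathbb E Z_S(v)\le x_S$.

For a pair $(s,t)$, charge edge $e$ to $s$ if $y_e(s)\ge f_e(s,t)/2$, and to $t$ otherwise. Assign each path of the pair to the part that it is in just before it first crosses between parts on an edge charged to $t$. If it never does so, assign it to the part containing $t$.

Let $g_S$ be the total fraction assigned to $S$. A path assigned to $S$ either starts in $S$ or enters it on an edge charged to $s$. It also either ends in $S$ or leaves it on an edge charged to $t$. Thus $g_S\le\min\{Z_S(s),Z_S(t)\}$.

Draw $s$ and $t$ independently. Then $\mathbb Eg_S\le x_S$ and $\mathbb Eg_S^2\le x_S^2$. For every pair, the values $g_S$ sum to one and at most $k$ are nonzero. The Cauchy–Schwarz and Jensen inequalities give
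$$1\ \le\sum_{S:\,x_S\ge1/k}x_S+\Big(\sum_{S:\,x_S<1/k}kx_S^2\Big)^{1/2}.$$
It follows that $\sum_S\psi(x_S)\ge1/4$. Since $\psi(4x)\ge4\psi(x)$, we conclude that $\Lambda_k\le16\lambda$.

**Upper bound.** Make $k$ copies of each terminal $s$, each of weight $b_s/k$. We arrange that the $j$th copies of any two terminals share a hub, and we send a $1/k$ fraction of their traffic through the subgraphs of these copies. If some vertex has weight above $B/2$, it serves as the only hub, as in §2.3.

Otherwise, repeat the flow argument of Lemma 12 with capacities $\psi(\Lambda_k\partial(R)/B)$ on the light sides. This gives a distribution $\mu$ with $\mu(R)\le\psi(\Lambda_k\partial(R)/B)$. The algorithm can replace $\Lambda_k$ by the least power of two for which a unit flow exists.

Lay out the vertices on $[0,1)$ as before. Choose the hubs of the $j$th copies using the points $(j-1+z(s,t))/k$. The interval of $R$ contains at most $k\mu(R)$ of the ranges $[(j-1)/k,j/k)$, and partly meets at most two others. Applying Lemma 11 to those two, the copies with a hub in $R$ have total weight at most
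$$B\mu(R)+\frac2k\Big(8B\sqrt{k\mu(R)}+12\max_sb_s\Big)\ \le\ \Big(17\Lambda_k+\frac{24\eta}k\Big)\partial(R).$$
The copies located in $R$ add at most $\Lambda_{\rm cut}\partial(R)$. Lemma 8 and Theorem 6 finish the proof. ∎

For the hypercube, the singleton partition and a coordinate cut give $\Lambda_k\ge\max\{1,\sqrt{n/k}/\log_2n\}$. Conversely, every light set satisfies $\partial(S)\ge|S|$, and $\psi(|S|x)\ge|S|\psi(x)$. Hence $\Lambda_k\le\max\{1,\sqrt{n/k}\}$, which proves the claim made after Theorem 5.

## 6 Conclusions

We gave polylogarithmic approximations for single-path oblivious routing in general undirected graphs, and a min–max formula for symmetric hose traffic. Two restrictions remain. For nonuniform hose bounds, our guarantee contains the additive term $\eta$. For the competitive ratio, we require unit capacities. Both arise because a heavy terminal or cluster may be unable to use some edges at all, and we do not know whether they can be removed. Our algorithms also control only congestion. It would be interesting to approximate reservation cost or path length at the same time.

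## Appendix A: Proof of Corollary 3

The statement for $\eta\le1$ and $\mathsf{Opt}\le1$ is immediate from Theorems 1 and 2.

Suppose that all bounds lie in $\{0,1\}$. For each capacity value $\theta$, delete the edges of capacity below $\theta$. If the terminals remain in one component, run the relevant algorithm on that component. Return the best routing found.

Let $\theta^*$ be the smallest capacity that an optimal routing uses for a pair whose demand can be positive. If there is no such edge, the instance is trivial. That pair alone can send one unit, so $\mathsf{Opt}\ge1/\theta^*$. For $\theta=\theta^*$, the optimal paths of all such pairs survive, and $\eta\le1/\theta^*\le\mathsf{Opt}$. The additive term is therefore absorbed.

Finally, the symmetric hose set with unit bounds on $K$ is contained in the permutation set on $K$, and the permutation set is contained in twice the symmetric set. So the guarantee of Theorem 1 transfers to permutation traffic with a loss of a factor of two. ∎
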